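\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\avol}{\widehat{\operatorname{vol}}}

\begin{document}
\title{The Radius of Supersingular Isogeny Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\equiv 1 \pmod{12}$ be prime. We show that the supersingular $\ell$-isogeny graph in characteristic $p$ has radius at most $(11/6+o(1))\log_\ell p$, and that almost every vertex is this close to all the others. The Ramanujan bound gives the constant $2$. The main step is an essentially optimal bound for the absolute third moment of the entries of a Hecke operator on the supersingular module, valid when the operator correlates weakly with those of small degree. We realize this moment as an intersection number at the nodes of an integral model of $X_0(p)\times X_0(p)$, and bound it by the heights of small points.
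\end{abstract}

\maketitle

\section{Introduction}
Let $p\equiv 1\pmod{12}$ be a prime and let $S$ be the set of isomorphism classes of supersingular elliptic curves over $\ovl{\bb F}_p$. It has $h=(p-1)/12$ elements, and the curve $E_x$ corresponding to $x\in S$ has automorphism group $\{\pm1\}$. For a prime $\ell\neq p$, the isogenies of degree $\ell$ make $S$ into an $(\ell+1)$-regular graph $\mc G(p,\ell)$. The eccentricity of a vertex is its largest distance to another vertex. The radius and the diameter are the smallest and the largest eccentricity.

\begin{theorem}\label{Radius}
Let $\eps>0$ and let $p\equiv1\pmod{12}$ be sufficiently large in terms of $\eps$. For every prime $\ell\ne p$, all but at most $p^{1-\eps/5}$ vertices of $\mc G(p,\ell)$ have eccentricity at most $(11/6+\eps)\log_\ell p+1$.
\end{theorem}

The graphs $\mc G(p,\ell)$ are Ramanujan \cite{Piz90}, so the argument of Lubotzky--Phillips--Sarnak \cite{LPS88} bounds their diameter by $2\log_\ell p+O(1)$. Lubetzky--Peres \cite{LP16} and Sardari \cite{Sar19} showed that in a Ramanujan graph most \emph{pairs} of vertices are at only about half this distance. Their variance argument allows $p^{3+o(1)}\ell^{-k}$ pairs at distance greater than $k$. This exceeds the number of vertices until $k$ is about $2\log_\ell p$, so it gives no further information on eccentricities. Distances in $\mc G(p,\ell)$ are also of interest in cryptography \cite{CGL09}, and they have been studied numerically in \cite{ACL23}. To our knowledge, the constant $2$ had not been lowered for the eccentricity of even one vertex.

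We deduce Theorem \ref{Radius} from a count of isogenies of any prescribed degree. For $p\nmid n$, let $A_n(x,y)$ be the number of cyclic subgroups of $E_x$ of order $n$ with quotient isomorphic to $E_y$. The matrix $A_n$ is symmetric, with row sums $\psi(n)=n\prod_{q\mid n}(1+1/q)$.

\begin{theorem}\label{Pairs}
Let $\eps>0$ and let $p\equiv1\pmod{12}$ be sufficiently large in terms of $\eps$. If $n\geq p^{11/6+\eps}$ is prime to $p$, then
$$\#\left\{(x,y)\in S^2:\ \left|A_n(x,y)-\frac{\psi(n)}h\right|\geq \eps\,\frac{\psi(n)}{h}\right\}\leq p^{2+\eps}\left(\frac pn\right)^{6/5}.$$
\end{theorem}

The variance argument gives the exponent $1$ in place of $6/5$.

\subsection{A simple case}\label{sec:simple}
We first describe the estimate for Hecke operators having no bias towards small degrees. Let $X=X_0(p)$ and let $w$ be its Atkin--Lehner involution. For $p\nmid m$, let $C_m\subset X\times X$ be the curve of pairs related by a cyclic $m$-isogeny, and let $wC_m$ be its image under $1\times w$. We call these curves \emph{Hecke curves}. For such a curve $C$ we put $d(C)=\psi(m)$, which is its degree over either factor, and
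\begin{align*}
A_C(x,y)&=A_m(x,y), &\sgn(C)&=1 &&\text{if } C=C_m,\\
A_C(x,y)&=A_m(x,y^{(p)}), &\sgn(C)&=-1 &&\text{if } C=wC_m.
\end{align*}
Here $y^{(p)}$ is the Frobenius conjugate of $y$. A \emph{Hecke cycle} is a finite real combination $t=\sum c_C\,C$ of Hecke curves. Its kernel is the function
$$K_t(z)=\sum_C c_C\sgn(C)\left(A_C(z)-\frac{d(C)}h\right),\qquad z\in S^2.$$

Let $f$ run over the $g=h-1$ newforms of weight two and level $p$, and let $t(f)\in\bb R$ be the eigenvalue of $t$ on $f$. The symmetric matrix $K_t$ kills the constants, and by Eichler's theorem its remaining eigenvalues are the $t(f)$, see \cite{Gro87}. Therefore
\begin{equation}\label{eq:inner}
\langle t,t'\rangle:=\sum_f t(f)t'(f)=\sum_{z\in S^2}K_t(z)K_{t'}(z).
\end{equation}
Write $\|t\|^2=\langle t,t\rangle$. For $a>0$, we say that $t$ is \emph{$a$-flat} if
\begin{enumerate}
\item $\|t\|\leq a$;
\item $|\langle t,C\rangle|\leq a\,d(C)$ for every Hecke curve with $d(C)\leq h/2$;
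\item $\sum_{x}|K_t(x,y)|\leq a$ for every $y\in S$.
\end{enumerate}

\begin{theorem}\label{Cubic}
If $t$ is an $a$-flat Hecke cycle, then
$$\sum_{z\in S^2}|K_t(z)|^3\leq a^3p^{-1+o(1)}.$$
\end{theorem}

Throughout, $o(1)$ tends to zero as $p\to\infty$, uniformly in the other data. By H\"older's inequality the left side is at least $\|t\|^3/h$, so the bound is essentially sharp when $\|t\|$ is comparable to $a$.

Suppose that $C_n$ were $a$-flat with $a=(pn)^{1/2+o(1)}$. Theorem \ref{Cubic} would then give Theorem \ref{Pairs} with exponent $3/2$, and Theorem \ref{Radius} with constant $5/3$. However, condition (2) would require square-root cancellation in traces of Hecke operators, which we cannot prove in this range.

The proof of Theorem \ref{Cubic} is geometric. The square of the Deligne--Rapoport model of $X$ has an ordinary double point at each $z\in S^2$, with local class group $\bb Z$. The cycle $t$ gives a divisor whose local class at $z$ is $K_t(z)$. After blowing up, we extend both this divisor and its negative so that they are nef on the exceptional quadrics. We have no formula for the arithmetic cube of either extension, but the sum of the two cubes is exactly $\sum_z|K_t(z)|^3\log p$. Flatness makes both divisors nef on the generic fibre after adding a small polarization. A variant of Zhang's inequality then bounds each cube from above.

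\subsection{The general case}
To avoid assuming that $C_n$ is flat, we write $C_n=t+s$, where $t$ is flat and $s$ is a combination of Hecke curves of small weighted degree. Theorem \ref{Cubic} controls $K_t$. A modest power saving for traces of Hecke operators shows that each coefficient of $s$ is small. Hence $K_s(x,y)$ can only be large if there are many different isogenies $E_x\to E_y$ of small degree. Two such isogenies give a non-scalar endomorphism of $E_x$, and these are counted by class numbers. Balancing the two contributions gives $11/6$.

\subsection{Further remarks}
We do not improve the bound on the diameter, since our estimates cannot exclude a single distant pair. The condition $p\equiv 1\pmod{12}$ is used to make all the nodes of $X$ modulo $p$ regular points of the model.

Signed third moments of Brandt matrices were related to intersection numbers by Gross--Keating \cite{GK93}, and to triple product $L$-functions by Gross--Kudla \cite{GK92}. Models of products of semistable curves were studied by Gross--Schoen \cite{GS95}. Our divisors have the shape of those in Vojta's proof of the Mordell conjecture \cite{Voj91}, with a Hecke cycle in place of the diagonal. The commutator argument of Proposition \ref{Rigidity} is a standard tool for automorphisms of modular curves \cite{KM88,DLM26}. For related characterizations of modular correspondences, see Clozel--Ullmo \cite{CU03}.

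\subsection{AI disclosure}
The arguments and the text of this paper were produced by an AI system.

\section{Curves of small degree on $X_0(p)\times X_0(p)$}
In this section we work over $\bb C$, with $p$ large. We use two known results. By Ribet \cite{Rib75}, the algebra $\End(J_0(p)_{\bb C})\otimes\bb Q$ is generated by Hecke operators, and in particular is commutative. By Abramovich \cite{Abr96}, the gonality of $X$ is at least $7(p+1)/800$.

\begin{proposition}\label{Rigidity}
Let $C\subset X\times X$ be an irreducible curve dominating both factors. If its degree $n_1$ over the first factor is less than $p/1000$, then $C$ is a Hecke curve.
\end{proposition}

\begin{proof}
We view $C$ and $T=C_2$ as maps from points to effective divisors. Since they commute on $J_0(p)$, for all $x,x'\in X$ we have a linear equivalence
$$CT(x)+TC(x')\sim TC(x)+CT(x').$$
Both sides are effective of degree $6n_1$, which is below the gonality, so they are equal. For $x'$ general, the terms involving $x'$ have support disjoint from those involving $x$. Hence $CT(x)=TC(x)$ for all $x$.

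For $x$ outside a finite set, let $\Lambda(x)$ be the finite set of norms $\|d\phi(x)\|$ in the hyperbolic metric, where $\phi$ runs over the local branches of $C$ at $x$. The branches of $T$ are isometries, so $CT=TC$ implies $\Lambda(x')\subseteq\Lambda(x)$ for $x'\in T(x)$. The orbit of a very general $x$ under iteration of $T$ avoids the finite set and is dense in $X$. Thus, for a branch $\phi$ on a small disc, the continuous function $\|d\phi\|$ takes finitely many values on a dense set, and so is constant. Comparing curvatures shows that the constant is $1$.

It follows that $\phi$ lifts to a M\"obius transformation $\gamma$ of the upper half plane. As $C$ has finite degree over both factors, $\gamma$ commensurates $\Gamma=\Gamma_0(p)$. Hence $\gamma\in\mathrm{PGL}_2^+(\bb Q)$ and $n_1=[\Gamma:\Gamma\cap\gamma^{-1}\Gamma\gamma]$.

By strong approximation this index is a product of local indices. The one at $p$ is a power of $p$, hence is $1$. So $\gamma$ preserves the edge of the Bruhat--Tits tree at $p$ fixed by $\Gamma$. After possibly multiplying by $w$, we can represent $\gamma$ by a primitive integer matrix which is upper triangular modulo $p$ and has determinant $m$ prime to $p$. These matrices form the double coset defining $C_m$.
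\end{proof}

Let $\xi=\frac12([0]+[\infty])$, and let $\xi_1,\xi_2$ be its pullbacks to $X\times X$. For a Hecke cycle $t=\sum c_CC$, put
$$D_t=\sum_C c_C\bigl(C-d(C)(\xi_1+\xi_2)\bigr).$$
This divisor has degree zero on the fibres of both projections.

\begin{proposition}\label{Nef}
If $t$ is $a$-flat, then both divisors $20a(\xi_1+\xi_2)\pm D_t$ are nef.
\end{proposition}

\begin{proof}
Let $C$ be an irreducible curve which is not a fibre. Let $n_1,n_2$ be its degrees over the two factors, and put $\nu=n_1+n_2$. By Ribet's theorem, $C$ acts on each newform $f$ by a real scalar $C(f)$, so $\langle t,C\rangle=\sum_f t(f)C(f)$ and $\|C\|$ make sense. The Lefschetz formula gives
$$D_t\cdot C=-2\langle t,C\rangle,\qquad C^2=2n_1n_2-2\|C\|^2.$$
We must show that $|\langle t,C\rangle|\leq10a\nu$. If $n_1<p/1000$, this follows from Proposition \ref{Rigidity} and condition (2). Otherwise $g\leq 84\nu$. Adjunction gives $C^2+(2g-2)\nu\geq0$, and so
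$$\|C\|^2\leq n_1n_2+g\nu\leq100\nu^2.$$
We conclude by Cauchy--Schwarz and condition (1).
\end{proof}

\section{Constructing Hermitian line bundles on the integral model}
We now prove Theorem \ref{Cubic}. After a small perturbation and doubling $a$, we may assume that $a$ and the coefficients of $t$ are rational. Divisors and line bundles will have rational coefficients and will be written additively.

Let $\mc X$ be the Deligne--Rapoport model of $X$ over $\bb Z$ \cite{DR73}. It is smooth away from $p$. Its fibre at $p$ consists of two lines $U_0,U_\infty$, each containing one cusp, which cross at points indexed by $S$. The completed local ring at such a node is $W[[u,v]]/(uv-p)$, where $W=W(\ovl{\bb F}_p)$. The involution $w$ exchanges the two lines and acts on the nodes by $x\mapsto x^{(p)}$.

The threefold $\mc X\times_{\bb Z}\mc X$ is singular exactly at the points $z\in S^2$. There it is the hypersurface $uv=u'v'$ in a regular local scheme with parameters $u,v,u',v'$. We choose these so that $u=0$ and $u'=0$ define $U_0$ in the two factors. Let $\mc Y$ be the blow-up of the singular points. It is regular, and the exceptional divisor over $z$ is the quadric $Q_z=\{uv=u'v'\}\subset\bb P^3$. Let $l$ and $l'$ be the classes of the lines
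$$\{u'=cu,\ v=cv'\}\qquad\text{and}\qquad\{u'=cv,\ u=cv'\}$$
respectively. Then $l^2=l'^2=0$, $l\cdot l'=1$ and $Q_z|_{Q_z}=-l-l'$.

Let $U_{ij}$ be the strict transform of $U_i\times U_j$, and put
$$V=U_{00}+U_{\infty\infty}-U_{0\infty}-U_{\infty0}.$$
We extend $\xi$ to $\mc X$ by taking the closures of the cusps. Writing $\mc C$ for the closure of $C$ in $\mc Y$, we define
$$\mc D=\sum_Cc_C\left(\mc C-d(C)(\xi_1+\xi_2)+\sgn(C)\frac{d(C)}{4h}V\right).$$

\begin{proposition}\label{Local}
The divisor $\mc D$ has degree zero on $U_i\times\{y\}$ and on $\{y\}\times U_i$, for every smooth geometric point $y$ of $\mc X_{\bb F_p}$. If $\mc D|_{Q_z}=\alpha_zl+\beta_zl'$, then $\alpha_z-\beta_z=K_t(z)$.
\end{proposition}

\begin{proof}
By linearity we may take $t=C$, and we put $d=d(C)$. Suppose first that $C=C_m$ and $y\in U_0$. The two projections from $X_0(pm)$ respect the components modulo $p$. Since $U_0\cdot U_\infty=-U_0^2=h$, the degrees of $\mc C$, $\xi_1+\xi_2$ and $V$ on $U_0\times\{y\}$ are $d$, $\frac12$ and $-2h$. On $U_\infty\times\{y\}$ they are $0$, $\frac12$ and $2h$. Thus $\mc D$ has degree zero on both curves. For $C=wC_m$ the two degrees of $\mc C$ are exchanged, which is compensated by $\sgn(C)$. The other cases follow by symmetry.

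As supersingular curves have only the automorphisms $\pm1$, both projections from $X_0(pm)$ are \'etale at the supersingular points. So near $z$, the closure of $C$ in $\mc X\times\mc X$ is formally the union of $A_C(z)$ graphs of $W$-isomorphisms between the two nodes.

For $C=C_m$ these isomorphisms preserve the branches, so they have the form $u'=cu$, $v'=c^{-1}v$ with $c$ a unit. The strict transform of each graph meets $Q_z$ in a line of class $l$. For $C=wC_m$ the branches are exchanged and the class is $l'$. Finally $V|_{Q_z}=2l'-2l$, while $\xi_1,\xi_2$ do not meet $Q_z$. Hence $\alpha_z-\beta_z=\sgn(C)(A_C(z)-d/h)$.
\end{proof}

We now define
$$\mc D_+=\mc D+\sum_z\min(\alpha_z,\beta_z)Q_z,\qquad \mc D_-=-\mc D-\sum_z\max(\alpha_z,\beta_z)Q_z.$$
The coefficients are Galois invariant, so these are divisors on $\mc Y$ over $\bb Z$. Their restrictions to $Q_z$ are $|K_t(z)|\,l$ and $|K_t(z)|\,l'$ in some order, and
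\begin{equation}\label{eq:sum}
\mc D_++\mc D_-=-\sum_z|K_t(z)|\,Q_z.
\end{equation}

Next we choose metrics. Let $\omega_f$ be the differential attached to $f$, scaled so that $\mu_f=\frac i2\omega_f\wedge\ovl\omega_f$ is a probability measure. The cohomology class of $D_t$ is represented by
$$\Omega=-\frac i2\sum_ft(f)\bigl(\omega_f(x)\wedge\ovl\omega_f(y)+\omega_f(y)\wedge\ovl\omega_f(x)\bigr).$$
Give $\mc D_+$ a conjugation invariant metric with curvature $\Omega$, and give $\mc D_-$ the dual metric. Call the resulting Hermitian line bundles $\ovl D_\pm$. Their sum is the vertical divisor \eqref{eq:sum} with the trivial metric. On $Q_z$ we have $\mc D_\pm^2=0$ and $\mc D_+\cdot\mc D_-=K_t(z)^2$. Therefore
\begin{equation}\label{eq:cubes}
\begin{aligned}
\ovl D_+^3+\ovl D_-^3&=(\ovl D_++\ovl D_-)\bigl(\ovl D_+^2-\ovl D_+\ovl D_-+\ovl D_-^2\bigr)\\
&=\sum_z|K_t(z)|^3\log p.
\end{aligned}
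\end{equation}

The functions $j$ and $j'=j\circ w$ define finite morphisms $\mc X\to\bb P^1_{\bb Z}$. Using the Fubini--Study metric, put
$$\ovl\xi=\frac1{2(p+1)}\bigl(j^*\ovl{\mc O}(1)+j'^*\ovl{\mc O}(1)\bigr).$$
This is the divisor $\xi$ with the Green function
$$G=\frac1{4(p+1)}\log\bigl((1+|j|^2)(1+|j'|^2)\bigr).$$
It is nef, meaning that it has semipositive curvature and non-negative degree on every closed integral subscheme of dimension one.

\begin{proposition}\label{Mixed}
For $i=1,2$ we have $-\ovl\xi_i\cdot\ovl D_\pm^2\leq\|t\|^2p^{-1+o(1)}$.
\end{proposition}

\begin{proof}
By symmetry we take $i=2$. Let $c$ be a cusp. The restriction of $\ovl D_\pm$ to $\mc X\times c$ has curvature zero, and has degree zero on all vertical curves by Proposition \ref{Local}. On the generic fibre it is a cuspidal class of degree zero, hence torsion by Manin--Drinfeld. So its self-intersection is zero. Integrating $\Omega^2$ over the first factor gives $-2\sum_ft(f)^2\mu_f$, and we obtain
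$$\ovl\xi_2\cdot\ovl D_\pm^2=\int_{X\times X}G(y)\,\Omega^2=-2\sum_ft(f)^2\int_XG\,\mu_f.$$

Since $\mu_f$ is $w$-invariant, it suffices to show that $\int\log(1+|j|^2)\mu_f\leq p^{o(1)}$. The integrand is $O(1)$ outside two cusp neighbourhoods. On the neighbourhood $\operatorname{Im}\tau\geq1$ of $\infty$ it is $O(\operatorname{Im}\tau)$. After applying $w$, the neighbourhood of $0$ becomes $\operatorname{Im}\tau\geq1/p$, with integrand $O(p\operatorname{Im}\tau)$.

Write $f=\sum a_f(r)q^r$ with $a_f(1)=1$, and let $(f,f)=\int_X|f|^2dx\,dy$. The Ramanujan bound gives
$$\int_X\log(1+|j|^2)\mu_f\ll1+\frac p{(f,f)}\sum_{r\geq1}a_f(r)^2\int_{1/p}^\infty ye^{-4\pi ry}dy\ll1+\frac{p\log^4p}{(f,f)}.$$
By Hoffstein--Lockhart \cite{HL94} we have $(f,f)\geq p^{1-o(1)}$.
\end{proof}

It remains to bound arithmetic cubes from above. For a Hermitian line bundle $\ovl L$, we write $L$ for its generic fibre and $\hgt_{\ovl L}$ for the absolute height. We write $\ovl L+c$ for the same bundle with its norm multiplied by $e^{-c}$. A sequence of algebraic points is \emph{generic} if each proper closed subset contains only finitely many of its terms. We use the following facts on projective arithmetic threefolds.
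\begin{itemize}
\item[(a)] The arithmetic volume $\avol$ is a birational invariant, and does not decrease on adding an effective bundle. If $\ovl N$ is nef, then $\avol(\ovl N)=\ovl N^3$ \cite{Mor09}.
\item[(b)] If $\ovl N$ and $\ovl B$ are nef, then $\avol(\ovl N-\ovl B)\geq\ovl N^3-3\ovl N^2\ovl B$. This is Yuan's inequality \cite{Yua08}, extended from ample to nef bundles by continuity \cite{Mor09}.
\item[(c)] If $\avol(\ovl L)>0$, then on suitable birational models we can write $\ovl L=\ovl N+\ovl F$, with $\ovl N$ ample, $\ovl F$ effective, and $\ovl N^3$ arbitrarily close to $\avol(\ovl L)$. This is arithmetic Fujita approximation \cite{Che10,Yua09}.
\item[(d)] If $\ovl N$ is ample and $(P_k)$ is generic, then $\ovl N^3\leq3N^2\liminf\hgt_{\ovl N}(P_k)$. This is Zhang's inequality \cite{Zha95}.
\end{itemize}
Our metrics need not be semipositive, so we need a version of (d) which only asks for semipositivity along the fibres of the second projection $\pi:\mc Y\to\mc X$.

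\begin{proposition}\label{Zhang}
Let $\ovl L$ be a Hermitian line bundle on $\mc Y$ with $L$ nef. Suppose that $\ovl L$ has non-negative degree on all curves contracted by $\pi$, and semipositive curvature on the complex fibres of $\pi$. Then for every generic sequence $(P_k)$ of bounded Weil height,
$$\ovl L^3\leq3L^2\liminf_k\hgt_{\ovl L}(P_k).$$
\end{proposition}

\begin{proof}
Both sides change continuously when we add a small multiple of an ample Hermitian line bundle. So we may assume that $L$ is ample, and that $\ovl L$ is $\pi$-ample with positive curvature on the fibres.

Let $\ovl B_0$ be an ample Hermitian line bundle on $\mc X$ of generic degree one and positive curvature, and put $\ovl B=\pi^*\ovl B_0$. For a large integer $s_0$, the bundle $\ovl L+s_0\ovl B$ is ample over $\bb Z$ and has positive curvature. Hence $\ovl H=\ovl L+s_0\ovl B+c_0$ is nef for some $c_0$. Put $\ovl L_s=\ovl L+s\ovl B+c$, where $c\geq c_0+s_0\ovl B_0^2$ is so large that $\ovl L_s^3\geq1$ for $0\leq s\leq s_0$.

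Let $s$ be rational in this range with $\avol(\ovl L_s)>0$, and write $\ovl L_s=\ovl N+\ovl F$ as in (c). Let $e\geq0$ be the degree of $F$ on the generic fibre of $\pi$. The projection formula gives $\ovl F\,\ovl B^2=e\ovl B_0^2$, and so
$$(\ovl L_s^2-\ovl N^2)\ovl B=\ovl F\,\ovl N\,\ovl B+\ovl F\,\ovl H\,\ovl B+e\bigl(c-c_0-(s_0-s)\ovl B_0^2\bigr)\geq0.$$
Here we used that the product of an effective bundle with two nef ones is non-negative. By (a) and (b), for rational $\eta>0$ we have $\avol(\ovl L_{s-\eta})\geq\ovl N^3-3\eta\ovl L_s^2\ovl B$. Letting $\ovl N^3$ tend to the volume, we get
$$\avol(\ovl L_{s-\eta})\geq\avol(\ovl L_s)-3\eta\,\ovl L_s^2\ovl B.$$
On the other hand, $\ovl L_{s-\eta}^3=\ovl L_s^3-3\eta\ovl L_s^2\ovl B+O(\eta^2)$.

The bundle $\ovl L_{s_0}$ is nef, so its volume equals its cube. Descending from $s_0$ to $0$ in equal steps of length $\eta$, we find inductively that $\avol(\ovl L_s)\geq\ovl L_s^3-O(\eta)$, which is positive when $\eta$ is small. Letting $\eta\to0$ gives
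$$\avol(\ovl L+c)\geq(\ovl L+c)^3=\ovl L^3+3cL^2.$$

Finally, write $\ovl L+c=\ovl N+\ovl F$ as in (c). As $L$ and $N$ are nef and $L-N$ is effective, we have $N^2\leq L^2$. Away from the support of $F$ we have $0\leq\hgt_{\ovl N}\leq\hgt_{\ovl L}+c$. So (d) gives
$$\avol(\ovl L+c)\leq3L^2\bigl(\liminf\hgt_{\ovl L}(P_k)+c\bigr).$$
Comparing the last two displays, the terms involving $c$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cubic}]
Put $\ovl\Xi=20a(\ovl\xi_1+\ovl\xi_2)$ and $\ovl L_\pm=\ovl\Xi+\ovl D_\pm$. We check the hypotheses of Proposition \ref{Zhang}. The generic fibres $L_\pm$ are nef by Proposition \ref{Nef}, and $\Omega$ vanishes on the fibres of $\pi$. The degree of $\ovl L_\pm$ is $20a$ on a smooth fibre of $\pi$, and is $10a$ on $U_i\times\{y\}$ if $y$ is not a node. The restriction to each $Q_z$ is nef.

The remaining contracted curves are the strict transforms $R$ of $U_i\times\{y\}$ with $y\in S$. The surface $U_{i0}$ is the blow-up of $U_i\times U_0$ at the points of $S^2$. On it, a general curve $U_i\times\{y'\}$ is equivalent to $R+\sum_xl_x$, where $l_x$ is a line in $Q_{(x,y)}$. Proposition \ref{Local} and condition (3) give
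$$\mc D_\pm\cdot R=-\sum_x\mc D_\pm\cdot l_x\geq-\sum_x|K_t(x,y)|\geq-a.$$
So $\ovl L_\pm$ has degree at least $9a$ on $R$.

Choose a generic sequence $P_k=(x_k,y_k)$ such that $j(x_k)$ and $j(y_k)$ are roots of unity. The Weil heights of $p$-isogenous $j$-invariants differ by $O(\log p)$ \cite{Paz19}, so $\hgt_{\ovl\Xi}(P_k)\ll a\log p/p$. By \eqref{eq:sum} we have $\hgt_{\ovl L_+}+\hgt_{\ovl L_-}\leq2\hgt_{\ovl\Xi}$. Also $L_+^2=L_-^2=800a^2-2\|t\|^2$. Adding the two inequalities from Proposition \ref{Zhang}, we obtain
$$\ovl L_+^3+\ovl L_-^3\leq O\!\left(\frac{a^3\log p}{p}\right).$$

We now expand the left side. Since $\ovl\Xi$ is trivial on each $Q_z$, we have $\ovl\Xi^2(\ovl D_++\ovl D_-)=0$. By \eqref{eq:cubes},
$$\ovl L_+^3+\ovl L_-^3=2\ovl\Xi^3+3\ovl\Xi\bigl(\ovl D_+^2+\ovl D_-^2\bigr)+\sum_z|K_t(z)|^3\log p.$$
The first term is non-negative because $\ovl\Xi$ is nef. The second is at least $-a^3p^{-1+o(1)}$ by Proposition \ref{Mixed} and condition (1). The theorem follows.
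\end{proof}

\section{Ruling out distant pairs}
To apply Theorem \ref{Cubic} to $C_n$, we need two estimates of a standard kind. The first says that Hecke curves of small degree are nearly orthogonal.

\begin{proposition}\label{Collisions}
Let $C,C'$ be Hecke curves of degrees $d,d'\leq h/2$, and let $\delta_{C,C'}$ be the Kronecker delta. Then
$$\sum_{z\in S^2}A_C(z)\bigl(A_{C'}(z)-\delta_{C,C'}\bigr)\leq
\begin{cases}p^{o(1)}dd'&\text{if }\sgn(C)=\sgn(C'),\\ p^{1/2+o(1)}dd'&\text{otherwise.}\end{cases}$$
Moreover $\|C\|^2\geq hd/2$, and $|\langle C,C'\rangle|\leq p^{1/2+o(1)}dd'$ if $C\neq C'$.
\end{proposition}

\begin{proof}
Let $\rho(N)$ be the number of pairs $(x,\alpha)$ with $\alpha\in\End(E_x)\setminus\bb Z$ of degree $N$. By Eichler's formula \cite[\S1]{Gro87}, the number of these with trace $b$ is $O(H(4N-b^2))$. Here $H$ is the Hurwitz class number, which satisfies $H(D)\ll_\eta D^{1/2+\eta}$. If $p\mid N$, then $\alpha$ lies in the maximal ideal of the local ring $\End(E_x)\otimes\bb Z_p$, and so $p\mid b$. For $N\leq p^2$ this gives
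$$\rho(N)\leq p^{o(1)}N,\qquad\rho(pN)\leq p^{1/2+o(1)}N.$$

Let $m,m'$ be the indices of $C,C'$. Then $A_C(x,y)$ counts, up to sign, the primitive $\phi\in\Hom(E_x,E_y)$ of degree $m$ or $pm$, according to $\sgn(C)$. The sum in the statement counts pairs $(\phi,\phi')$, each taken up to sign, with $\phi\neq\pm\phi'$. If both signs are $-1$, replacing $y$ by $y^{(p)}$ reduces us to the case where both are $1$.

So $\alpha=\widehat{\phi'}\phi$ is an endomorphism of degree $mm'$ if the signs agree, and of degree $pmm'$ otherwise. It is not a scalar, as $\phi$ and $\phi'$ are not proportional. Up to signs, the pair is determined by $\alpha$ together with a cyclic subgroup of order $m$ of $\ker\alpha$. If $\alpha=k\alpha_0$ with $\alpha_0$ primitive, then at most $km$ points of $\ker\alpha$ are killed by $m$. Hence there are at most $km/\varphi(m)$ such subgroups. Summing $(km/\varphi(m))\,\rho(\deg\alpha/k^2)$ over $k^2\mid mm'$ proves the first claim.

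By \eqref{eq:inner} we have
$$\langle C,C'\rangle=\sgn(C)\sgn(C')\Bigl(\sum_zA_C(z)A_{C'}(z)-dd'\Bigr).$$
This gives the bound for $C\neq C'$. For $C=C'$ we use $\sum A_C^2\geq\sum A_C=hd$.
\end{proof}

The second estimate is a power saving for traces. We remove the harmonic weights from the Petersson formula in the manner of Kowalski--Michel \cite{KM99}.

\begin{proposition}\label{Trace}
Let $p\leq n\leq p^3$ with $p\nmid n$, and let $C$ be a Hecke curve with $d(C)\leq h/2$. Then
$$|\langle C_n,C\rangle|\leq p^{o(1)}(pn)^{5/8}d(C).$$
\end{proposition}

\begin{proof}
Let $w_f$ be the eigenvalue of $w$ on $f$. We claim that for $i\in\{0,1\}$ and $N\leq p^4$ prime to $p$,
\begin{equation}\label{eq:trace}
\Bigl|\sum_fw_f^i\,a_f(N)\Bigr|\leq p^{o(1)}\bigl(p+(pN)^{5/8}\bigr).
\end{equation}
In terms of the usual Hecke operators, $C_n=\sum_{k^2\mid n}\mu(k)T_{n/k^2}$ and $T_bT_c=\sum_{e\mid(b,c)}eT_{bc/e^2}$. So if $C$ has index $m$, the claim bounds $|\langle C_n,C\rangle|$ by
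$$p^{o(1)}\sum_{e\mid m}e\bigl(p+(pnm/e^2)^{5/8}\bigr),$$
which suffices.

For $N\geq p^3$, \eqref{eq:trace} follows from the Ramanujan bound. Let $N<p^3$, and put $R=(p^3/N)^{1/4}$ and $\lambda_f(r)=a_f(r)/\sqrt r$. The harmonic weight $\kappa_f=1/(4\pi(f,f))$ satisfies $\kappa_f\leq p^{-1+o(1)}$ and $c_p\kappa_fL(1,\sym^2f)=1$, where $c_p\asymp p$ is independent of $f$. A contour shift gives
$$L(1,\sym^2f)=\sum_{\substack{e,k\geq1\\p\nmid e}}\frac{\lambda_f(k^2)}{e^2k}\exp\Bigl(-\frac{e^2k}R\Bigr)-\frac1{2\pi\sqrt{-1}}\int_{(-1/2)}L(1+s,\sym^2f)\Gamma(s)R^sds.$$
We multiply this by $c_p\kappa_fw_f^i\lambda_f(N)$ and sum over $f$. Iwaniec--Michel \cite{IM01} proved that $\sum_f|L(s,\sym^2f)|^2\leq|s|^{O(1)}p^{1+o(1)}$ on the line $\operatorname{Re}s=1/2$. So the integral contributes at most $p^{1+o(1)}R^{-1/2}$. The terms with $k\geq p$ are negligible since $R\leq p^{3/4}$.

For $k<p$ we use $w_f\lambda_f(N)=-\sqrt p\,\lambda_f(pN)$ and the Petersson formula \cite[Chapter 14]{IK04}
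$$\sum_f\kappa_f\lambda_f(r)\lambda_f(k^2)=\delta_{r,k^2}-2\pi\sum_{c\geq1}\frac{\operatorname{Kl}(r,k^2;pc)}{pc}J_1\Bigl(\frac{4\pi k\sqrt r}{pc}\Bigr).$$
When $r=pN$, the Kloosterman sum vanishes if $p\mid c$, and otherwise is minus a Kloosterman sum of modulus $c$. Weil's bound and $J_1(x)\ll\min(1,x)$ then give, for both values of $i$,
$$\Bigl|\sum_f\kappa_fw_f^i\lambda_f(N)\lambda_f(k^2)\Bigr|\leq\delta_{N,k^2}+N^{1/4}k^{1/2}p^{-3/4+o(1)}.$$
Altogether,
$$\Bigl|\sum_fw_f^i\lambda_f(N)\Bigr|\leq p^{1+o(1)}\bigl(N^{-1/2}+R^{-1/2}+R^{1/2}N^{1/4}p^{-3/4}\bigr).$$
Multiplying by $\sqrt N$ gives \eqref{eq:trace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Pairs}]
Put $\tau=\eps\psi(n)/h$, so that $\tau\geq\eps n/p$. We must count the $z$ with $|K_{C_n}(z)|\geq\tau$. By the Ramanujan bound, $K_{C_n}$ has operator norm at most $n^{1/2+o(1)}$. So there are no such $z$ if $n>p^3$, and we assume $n\leq p^3$. We also have $\|C_n\|^2\leq p^{1+o(1)}n$.

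Put $a=p^{2/5}n^{3/5}$. Among the Hecke cycles $s=\sum c_CC$ supported on curves with $d(C)\leq h/2$, choose one minimizing
$$\|C_n-s\|^2+2aM,\qquad\text{where }M=\sum_C|c_C|\,d(C).$$
Let $t=C_n-s$. Comparing with $s=0$ gives
\begin{equation}\label{eq:mass}
\|t\|\leq\|C_n\|\leq a,\qquad M\leq\frac{\|C_n\|^2}{2a}\leq p^{3/5+o(1)}n^{2/5}.
\end{equation}
Varying a single coefficient gives $|\langle t,C\rangle|\leq a\,d(C)$ whenever $d(C)\leq h/2$. By Cauchy--Schwarz, for every $y$ we have
$$\sum_x|K_t(x,y)|\leq h^{1/2}n^{1/2+o(1)}+2M\leq a.$$
So $t$ is $a$-flat, and Theorem \ref{Cubic} gives
\begin{equation}\label{eq:flatcount}
\#\{z:|K_t(z)|\geq\tau/4\}\ll\frac{a^3p^{-1+o(1)}}{\tau^3}\ll_\eps p^{16/5+o(1)}n^{-6/5}.
\end{equation}

We now turn to $s$. For each $C$ in its support,
$$c_C\|C\|^2=\langle C_n,C\rangle-\langle t,C\rangle-\sum_{C'\neq C}c_{C'}\langle C',C\rangle.$$
Propositions \ref{Collisions} and \ref{Trace}, together with \eqref{eq:mass}, give
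$$|c_C|\leq p^{-1+o(1)}\bigl((pn)^{5/8}+a+p^{1/2}M\bigr)\leq\frac np\,p^{o(1)}\bigl(p^{-1/16}+p^{-1/3}+p^{-3\eps/5}\bigr),$$
where we used $n\geq p^{11/6+\eps}$. Thus $|c_C|\leq\tau/8$ for large $p$. We also have $M/h\leq\tau/4$.

Put $\Sigma_\pm(z)=\sum_{\sgn(C)=\pm1}|c_C|A_C(z)$, so that $|K_s|\leq\Sigma_++\Sigma_-+\tau/4$. Expanding the square, we get
$$\Sigma_\pm(z)^2\leq\frac\tau8\,\Sigma_\pm(z)+\sum_{\sgn(C)=\sgn(C')=\pm1}|c_Cc_{C'}|\,A_C(z)\bigl(A_{C'}(z)-\delta_{C,C'}\bigr).$$
The last sum is always non-negative, and it is at least $\tau^2/32$ when $\Sigma_\pm(z)\geq\tau/4$. By Proposition \ref{Collisions}, its total over all $z$ is at most $p^{o(1)}M^2$. Hence
\begin{equation}\label{eq:shortcount}
\#\{z:\Sigma_\pm(z)\geq\tau/4\}\ll\frac{p^{o(1)}M^2}{\tau^2}\ll_\eps p^{16/5+o(1)}n^{-6/5}.
\end{equation}
Since $K_{C_n}=K_t+K_s$, every $z$ with $|K_{C_n}(z)|\geq\tau$ is counted in \eqref{eq:flatcount} or \eqref{eq:shortcount}. As $p^{16/5}n^{-6/5}=p^2(p/n)^{6/5}$, this proves the theorem.
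\end{proof}

\begin{proof}[Proof of Theorem \ref{Radius}]
If $\eps\geq1$, the statement follows from the Ramanujan bound, so assume $\eps<1$. Let $k=\lceil(11/6+\eps)\log_\ell p\rceil$ and $n=\ell^k$. By Theorem \ref{Pairs}, the number of pairs with $A_n(x,y)=0$ is at most $p^{2+\eps}(p/n)^{6/5}\leq p^{1-\eps/5}$. If $x$ is the first entry of no such pair, then $E_x$ has a cyclic isogeny of degree $\ell^k$ to every supersingular curve. Its eccentricity is therefore at most $k$.
\end{proof}

\begin{thebibliography}{DLM26}
\bibitem[Abr96]{Abr96} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996).
\bibitem[ACL23]{ACL23} S. Arpin, C. Camacho-Navarro, K. Lauter, J. Lim, K. Nelson, T. Scholl and J. Sot\'akov\'a, \emph{Adventures in Supersingularland}, Exp. Math. 32 (2023).
\bibitem[CGL09]{CGL09} D. Charles, E. Goren and K. Lauter, \emph{Cryptographic hash functions from expander graphs}, J. Cryptology 22 (2009).
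\bibitem[Che10]{Che10} H. Chen, \emph{Arithmetic Fujita approximation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).
\bibitem[CU03]{CU03} L. Clozel and E. Ullmo, \emph{Correspondances modulaires et mesures invariantes}, J. Reine Angew. Math. 558 (2003).
\bibitem[DLM26]{DLM26} V. Dose, G. Lido and P. Mercuri, \emph{Automorphisms of general modular curves}, arXiv:2610.08998.
\bibitem[DR73]{DR73} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349 (1973).
\bibitem[GK92]{GK92} B. Gross and S. Kudla, \emph{Heights and the central critical values of triple product $L$-functions}, Compositio Math. 81 (1992).
\bibitem[GK93]{GK93} B. Gross and K. Keating, \emph{On the intersection of modular correspondences}, Invent. Math. 112 (1993).
\bibitem[Gro87]{Gro87} B. Gross, \emph{Heights and the special values of $L$-series}, CMS Conf. Proc. 7 (1987).
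\bibitem[GS95]{GS95} B. Gross and C. Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier 45 (1995).
\bibitem[HL94]{HL94} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).
\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloq. Publ. 53 (2004).
\bibitem[IM01]{IM01} H. Iwaniec and P. Michel, \emph{The second moment of the symmetric square $L$-functions}, Ann. Acad. Sci. Fenn. Math. 26 (2001).
\bibitem[KM88]{KM88} M. Kenku and F. Momose, \emph{Automorphism groups of the modular curves $X_0(N)$}, Compositio Math. 65 (1988).
\bibitem[KM99]{KM99} E. Kowalski and P. Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. 100 (1999).
\bibitem[LP16]{LP16} E. Lubetzky and Y. Peres, \emph{Cutoff on all Ramanujan graphs}, Geom. Funct. Anal. 26 (2016).
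\bibitem[LPS88]{LPS88} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).
\bibitem[Mor09]{Mor09} A. Moriwaki, \emph{Continuity of volumes on arithmetic varieties}, J. Algebraic Geom. 18 (2009).
\bibitem[Paz19]{Paz19} F. Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory 15 (2019).
\bibitem[Piz90]{Piz90} A. Pizer, \emph{Ramanujan graphs and Hecke operators}, Bull. Amer. Math. Soc. 23 (1990).
\bibitem[Rib75]{Rib75} K. Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. 101 (1975).
\bibitem[Sar19]{Sar19} N. T. Sardari, \emph{Diameter of Ramanujan graphs and random Cayley graphs}, Combinatorica 39 (2019).
\bibitem[Voj91]{Voj91} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).
\bibitem[Yua08]{Yua08} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
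\bibitem[Yua09]{Yua09} X. Yuan, \emph{On volumes of arithmetic line bundles}, Compos. Math. 145 (2009).
\bibitem[Zha95]{Zha95} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).
\end{thebibliography}

\end{document}
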